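\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{que}[thm]{Question}

\def\Aut{{\rm Aut}}
\def\Cont{{\rm Cont}}
\def\Diff{{\rm Diff}}
\def\id{{\rm id}}
\def\Int{{\rm Int}\,}
\def\Map{{\rm Map}}
\def\TCont{{\rm TCont}}
\def\Top{{\rm Top}}
\def\bH{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Sm{{\mathcal S}}
\def\Sf{{\mathcal S}^{\rm f}}

\numberwithin{equation}{section}

\title[Smoothing theory for topological contact manifolds]{Smoothing theory for topological contact manifolds: classification, existence, and a Morlet theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A topological contact manifold is defined by an atlas whose coordinate changes are locally uniform limits of contact embeddings.
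We prove in every dimension $2n+1$ that the space of smooth contact structures compatible with such an atlas is weakly equivalent to the space of lifts of the tangent microbundle to $BU(n)$.
This yields a contact version of Morlet's delooping theorem, and an existence $h$-principle for topological contact structures.
It also shows that the homotopy fiber of the inclusion of the contact diffeomorphisms into the contact homeomorphisms depends only on the almost contact structure.
In dimension three this inclusion is a weak homotopy equivalence.
The main tools are an extension theorem for $C^0$-small contact embeddings, and convex hypersurface theory.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}
Suppose $M$ is a topological manifold of dimension $m \ge 5$.
By the theory of Kirby and Siebenmann \cite{KS}, the smooth structures on $M$ are classified by the lifts of its tangent microbundle from $B\Top (m)$ to $BO (m)$.
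The local form of this statement is Morlet's theorem \cite{BL, KS}
	\[ B\Diff_c (\R^m) \simeq \Omega^m_0 \left( \Top (m) / O (m) \right). \]
Together these results reduce the comparison of smooth and topological manifolds to homotopy theory.

Contact geometry also has a topological category.
S.~M\"uller and P.~Spaeth introduced the group $\Aut (M,\xi)$ of $C^0$-limits of contact diffeomorphisms with convergent conformal factors, and proved that its smooth elements are contact \cite{MS1}.
They later removed the hypothesis on the conformal factors \cite{MS2}.
It is thus natural to call a homeomorphism \emph{contact} if it is locally a uniform limit of contact embeddings, and to define a \emph{topological contact manifold} by an atlas with such coordinate changes.
A \emph{smoothing} is a smooth contact structure compatible with the atlas.

The purpose of this article is to establish smoothing theory in this category.
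Write $\TCont_n$ for the group of germs of contact homeomorphisms of $(\R^{2n+1},0)$.
The subgroup $\Cont_n$ of smooth germs is homotopy equivalent to $U (n)$.
We set
	\[ F_n = \TCont_n / \Cont_n. \]
The tangent microbundle of a topological contact manifold $M$ is classified by a map $\tau_M \colon M \to B\TCont_n$, and a smoothing lifts this map to $B\Cont_n \simeq BU (n)$.

\begin{thm}[Classification of smoothings] \label{thm:classification}
Let $M$ be a topological contact manifold of dimension $2n+1$.
The map from the space $\Sm (M)$ of smoothings of $M$ to the space of lifts of $\tau_M$ to $BU (n)$ is a weak homotopy equivalence.
In particular, $M$ has a smoothing if and only if $\tau_M$ lifts.
If $M$ is closed, then isotopy classes of smoothings correspond bijectively to vertical homotopy classes of lifts.
\end{thm}

Precise definitions are given in Sections~\ref{sec:topological} and \ref{sec:families}.
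No overtwistedness is assumed.
Smooth contact structures on a smooth manifold do not satisfy an $h$-principle, but by the theorem they do once the underlying topological contact structure is fixed.
The first consequence concerns the group of compactly supported contact diffeomorphisms of the standard structure $\xi_0$.

\begin{thm}[Contact Morlet theorem] \label{thm:morlet}
For every $n \ge 1$ there is a weak equivalence
	\[ B\Diff_c (\R^{2n+1},\xi_0) \simeq \Omega^{2n+1}_0 F_n. \]
In particular, $\pi_k \Diff_c (\R^{2n+1},\xi_0) \cong \pi_{k+2n+2} F_n$ for all $k \ge 0$.
\end{thm}

Denote by $\TCont (M)$ the group of contact homeomorphisms of $M$.

\begin{thm}[Comparison of the automorphism groups] \label{thm:groups}
Let $(M,\xi)$ be a closed contact manifold, and let $\Gamma (\xi)$ be the space of sections of the bundle with fiber $F_n$ associated to the unitary frame bundle of $\xi$.
There is a homotopy fiber sequence
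	\[ \Diff (M,\xi) \longrightarrow \TCont (M) \longrightarrow \Gamma (\xi). \]
The homotopy fiber $\Omega \Gamma (\xi)$ of the inclusion therefore depends only on $M$ and the complex vector bundle $\xi$.
\end{thm}

For example, this fiber is the same for a tight and an overtwisted structure in one almost contact class.
Combining Theorem~\ref{thm:classification} with the theorem of Borman, Eliashberg, and Murphy \cite{BEM}, we also reduce the existence of topological contact structures to homotopy theory.

\begin{thm}[Existence $h$-principle] \label{thm:existence}
Let $M$ be a closed topological manifold of dimension $2n+1 \ge 5$.
Every lift of its tangent microbundle from $B\Top (2n+1)$ to $B\TCont_n$ is vertically homotopic to the lift defined by a topological contact structure on $M$.
\end{thm}

We do not compute the homotopy groups of $F_n$ for $n \ge 2$.
For $n = 1$ we obtain a complete answer.

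\begin{thm}[Dimension three] \label{thm:three}
The space $F_1$ is weakly contractible.
Hence the space of smoothings of every topological contact three-manifold is non-empty and weakly contractible, and $\Diff (M,\xi) \to \TCont (M)$ is a weak homotopy equivalence for every closed contact three-manifold.
\end{thm}

Earlier work on contact homeomorphisms has concentrated on submanifolds \cite{Ush, DRS, Sto} and on conjugacy classes and norms \cite{SS}.
For manifolds defined by $C^0$-atlases, the closest results known to us concern the symplectic case.
D.~Joksimovi\'c ruled out Lipschitz symplectic atlases on spheres of dimension at least four \cite{Jok}, and D.~Cristofaro-Gardiner and B.~Zhang associated a bi-Lipschitz structure to every topological symplectic manifold \cite{CGZ}.

The overall plan of our proof is the classical one of \cite{KS, BL}, in the form given by Gromov's theory of flexible sheaves \cite{Gro}.
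It requires two geometric ingredients, whose classical proofs do not apply to contact manifolds.

The first is an isotopy extension theorem for contact homeomorphisms, the analog of the theorems of \v Cernavski\u\i\ \cite{Cer} and Edwards--Kirby \cite{EK}.
After a review in Section~\ref{sec:review} and the basic definitions in Section~\ref{sec:topological}, we prove the underlying extension theorem in Section~\ref{sec:extension}.
In place of the torus trick, we extend an embedding by words in its rescaled conjugates.
Telescoping products of conjugates are suggested by the wrapping construction of Edwards (see \cite{Sie}), and copies at Whitney scale by Sullivan's hyperbolic construction \cite{Sul}.
Isotopy extension and fragmentation are deduced in Section~\ref{sec:isotopy}.

The second ingredient is the triviality of a family of smoothings near a compact set.
Gray stability provides this for short time only.
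In Section~\ref{sec:families} we reach all times by means of the convex hypersurfaces of Honda and Huang, which take over the role of engulfing in the bundle theorem of \cite{KS}.

Theorem~\ref{thm:classification} is proved in Section~\ref{sec:classification}, and Theorems~\ref{thm:morlet} and \ref{thm:groups} in Section~\ref{sec:groups}.
Sections~\ref{sec:three} and \ref{sec:existence} treat dimension three and existence, and can be read independently of each other.

\section{Review of contact geometry and the Heisenberg group} \label{sec:review}
All manifolds are Hausdorff, second countable, and without boundary unless stated otherwise.
Contact structures are cooriented.
A \emph{contact embedding} is smooth, has codimension zero, and preserves the cooriented contact structure.

A contact vector field $X$ is determined by its Hamiltonian $\alpha (X)$, where $\alpha$ is a contact form.
It can therefore be cut off by multiplying the Hamiltonian with a function, and the result does not depend on $\alpha$.
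For an open set $U$, we write $\Diff_0 (U,\xi)$ for the group of time-one maps of compactly supported contact isotopies of $U$.
We use two standard facts from \cite{Ban}.
\begin{itemize}
	\item Given an open cover $\{ U_i \}$ of $U$, the groups $\Diff_0 (U_i,\xi)$ generate $\Diff_0 (U,\xi)$.
	\item The Legendrian graph of a contact embedding close to the inclusion is, in Lychagin's chart, the one-jet of a small function. Conversely, every small function defines such an embedding.
\end{itemize}

A hypersurface is \emph{convex} if it is transverse to a contact vector field.

\begin{thm}[Honda--Huang \cite{HH}; see {\cite[Theorem~1.1]{EP}}] \label{thm:convex}
Every closed cooriented hypersurface in a contact manifold can be made convex by a $C^0$-small isotopy.
\end{thm}

Our local model is the Heisenberg group $\bH = \R^n \times \R^n \times \R$, with product
	\[ (x,y,z) (x',y',z') = \left( x + x', y + y', z + z' + \tfrac12 (x \cdot y' - y \cdot x') \right) \]
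and contact structure $\xi_0 = \ker \left( dz - \frac12 (x \cdot dy - y \cdot dx) \right)$.
The left translations $L_a$ and the dilations $\delta_\lambda (x,y,z) = (\lambda x, \lambda y, \lambda^2 z)$ are affine contact diffeomorphisms.
We use the Kor\'anyi metric
	\[ d (a,b) = \| a^{-1} b \|, \qquad \| (x,y,z) \|^4 = (|x|^2 + |y|^2)^2 + 16 z^2. \]
It is left invariant, and $\delta_\lambda$ multiplies it by $\lambda$.
Its open balls $B (a,r)$ are convex.

\section{Topological contact manifolds} \label{sec:topological}

\begin{dfn}[Contact homeomorphism]
A continuous injective map between contact manifolds of the same dimension is a \emph{topological contact embedding} if every point has a neighborhood on which the map is a uniform limit of contact embeddings.
A bijective topological contact embedding is a \emph{contact homeomorphism}.
\end{dfn}

The same term has a narrower meaning in \cite{MS1}.
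The group $\TCont (M)$ of contact homeomorphisms in our sense contains $\Aut (M,\xi)$.

Suppose topological embeddings $f_i$ converge to an embedding $f$ uniformly on a closed ball $B$.
By degree theory, each compact subset of $f (\Int B)$ lies in $f_i (\Int B)$ for large $i$, and $f_i^{-1} \to f^{-1}$ uniformly there.
We use this fact without further comment.
It shows that topological contact embeddings are closed under composition and inversion.

\begin{lem}[Conjugation] \label{lem:conjugation}
Let $f \colon (U,\xi) \to (V,\xi')$ be a contact homeomorphism, and $g \in \Diff_0 (U,\xi)$.
Then $f g f^{-1}$ is a uniform limit of elements of $\Diff_0 (V,\xi')$ supported in a common compact set.
\end{lem}

\begin{proof}
By fragmentation, we may assume that $g \in \Diff_0 (B,\xi)$, where $B$ is a small ball and $f$ is a uniform limit of contact embeddings $f_i$ near $\overline B$.
Extend $f_i g f_i^{-1}$ by the identity.
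These maps belong to $\Diff_0 (V,\xi')$ for large $i$, and converge to $f g f^{-1}$.
\end{proof}

\begin{lem} \label{lem:closed}
\begin{enumerate}
	\item[(i)] An injective, locally uniform limit of topological contact embeddings is a topological contact embedding.
	\item[(ii)] A compactly supported contact homeomorphism $h$ of $B = B (0,r)$ is a uniform limit of elements of $\Diff_0 (B,\xi_0)$. It is joined to the identity by the path $\delta_t h \delta_t^{-1}$, $0 < t \le 1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be a topological contact embedding of an open set $U \subset \bH$ containing a closed ball $D$.
Cutting off a flow of dilations gives $g \in \Diff_0 (U,\xi_0)$ that maps $D$ into a ball on which $f$ is a uniform limit of contact embeddings.
Since $f = (f g^{-1} f^{-1}) \circ f \circ g$, Lemma~\ref{lem:conjugation} shows that $f$ is such a limit on all of $D$.
Now (i) follows by a diagonal argument.

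For (ii), choose $g_i \in \Diff_0 (B,\xi_0)$ that shrink the support of $h$ to a point.
Then $g_i h^{-1} g_i^{-1} \to \id$, so $h = \lim \, (h g_i h^{-1}) g_i^{-1}$, and Lemma~\ref{lem:conjugation} applies.
The last statement is the Alexander trick.
\end{proof}

\begin{dfn}[Topological contact manifold]
A \emph{topological contact structure} on a topological manifold $M$ is a maximal atlas, modeled on $\bH$, whose coordinate changes are contact homeomorphisms.
A \emph{smoothing} is a maximal subatlas whose coordinate changes are contact embeddings.
Two smoothings are \emph{isotopic} if one is the pull-back of the other by a map in the identity path component of $\TCont (M)$.
\end{dfn}

By Darboux's theorem, a smoothing is the same as a differentiable structure together with a contact structure that induces the given atlas.

As usual in smoothing theory, spaces of germs are simplicial sets.
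A $k$-simplex of $\TCont_n$ is a germ along $\Delta^k \times \{ 0 \}$ of a continuous family of topological contact embeddings that fix $0 \in \bH$.
It belongs to $\Cont_n$ if the embeddings are smooth, with all derivatives continuous on the total space.

For a smooth germ $g$, the conjugates $\delta_\lambda^{-1} g \delta_\lambda$ converge as $\lambda \to 0$ to a map $(w,z) \mapsto (A w, c z)$, where $c > 0$ and $A$ multiplies the symplectic form by $c$.
Thus $\Cont_n \simeq \R_{>0} \times Sp (2n,\R) \simeq U (n)$.

A chart $c$ of $M$ trivializes the tangent microbundle $M \times M \to M$ over its image by $(p,y) \mapsto (p, c (c^{-1} (p) \cdot y))$.
The transition germs lie in $\TCont_n$, and they lie in $\Cont_n$ for the charts of a smoothing.
This defines $\tau_M$ and the map in Theorem~\ref{thm:classification}.

\section{The extension theorem} \label{sec:extension}

\begin{thm}[Extension of small embeddings] \label{thm:extension}
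Let $K \subset U \subset \bH$ with $K$ compact and $U$ open, and let $\eta > 0$.
There exist a compact set $Z \subset U$ and $\epsilon > 0$ with the following property.
To every topological contact embedding $h \colon U \to \bH$ that moves the points of $Z$ by less than $\epsilon$, one can assign a contact homeomorphism $E (h)$ of $\bH$ supported in $Z$, such that
\begin{enumerate}
	\item[(i)] $E (h) = h$ on a neighborhood of $K$ that is independent of $h$,
	\item[(ii)] $E (h) (x) = x$ whenever $h$ is the identity on $U \cap B (x,\eta)$, and
	\item[(iii)] $E$ is continuous with respect to uniform convergence on $Z$.
\end{enumerate}
\end{thm}

If $g$ is a contact embedding that expands by a factor $1 / r$, then $g^{-1} h g$ moves points $r$ times as far as $h$ does.
We use such conjugates with $r \to 0$ toward the boundary of the support.
The map $h$ itself cannot be cut off, but the smooth maps $g$ can.
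We therefore patch the conjugates together as formal words in these maps, and substitute $h$ only at the end.

\begin{proof}
After a dilation, we may assume $\eta \ge 10$, and that $U$ contains the closed $300$-neighborhood $Z$ of $K$.
Set
	\[ \rho (x) = \max \left( 0, \min \left( 1, 2 - d (x,K) / 100 \right) \right), \qquad X = \{ \rho > 0 \}. \]
Steps 1--3 use only that $\rho \colon \bH \to [0,1]$ is $\frac{1}{100}$-Lipschitz.
A constant is called \emph{uniform} if it depends only on $n$.
Estimates near $x \in X$ refer to the chart $A_x = L_x \delta_{\rho (x)}$.

\smallskip
\emph{Step 1. A Whitney cover.}
Choose a maximal set of points $a_i \in X$ such that $d (a_i,a_j) \ge \min (\rho_i,\rho_j)$ for $i \ne j$, where $\rho_i = \rho (a_i)$.
By maximality, every $x \in X$ satisfies $d (x,a_i) < \min (\rho (x),\rho_i)$ for some $i$.
Write $t B_i = B (a_i, t \rho_i)$.
If $10 B_i$ meets $10 B_j$, then $\rho_i$ and $\rho_j$ are comparable.
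Comparing volumes, each $10 B_i$ meets fewer than $N$ others, for a uniform $N$.
Color the points with $N$ colors, so that the balls $10 B_i$ of each color are disjoint.

Fix a smooth function $b \colon \bH \to [0,1]$ that equals $1$ on $B (0,1)$ and is supported in $B (0,2)$.
For each color $c$, let $u_c$ be the sum of the functions $b \circ A_{a_i}^{-1}$ over the points of that color.
Then $\max_c u_c = 1$ on $X$, and the derivatives of $u_c \circ A_x$ are uniformly bounded on $B (0,1)$.

\smallskip
\emph{Step 2. Systems of words.}
For $0 \le k \le N$ and $0 < \theta < 1$, put
	\[ D^k_\theta (x) = B (x, \theta \rho (x)) \times \{ v \in \R^k \mid | v_c - u_c (x) | < \theta \text{ for } c \le k \}. \]
A \emph{letter} at $x$ is a smooth map $g \colon D^k_\theta (x) \to B (x,8)$ such that each $g_v = g (\cdot,v)$ is a contact embedding.
A \emph{word} is a formal product $g_1^{\pm 1} \cdots g_l^{\pm 1}$ of letters.
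Two words \emph{agree on} a set $D$ if they define the same element of the free group generated by all maps $D \to \bH$.
A \emph{$k$-system} consists of a uniform $\theta$ and a word $w_x$ at each $x \in X$, subject to three conditions.
\begin{enumerate}
	\item[(a)] The length of $w_x$ is uniformly bounded.
	\item[(b)] For each letter $g$ of $w_x$, the derivatives of each order of the map $(y,v) \mapsto L_x^{-1} g_v A_x (y)$ are uniformly bounded. So is the inverse of its differential in $y$.
	\item[(c)] The words $w_x$ and $w_{x'}$ agree on $D^k_\theta (x) \cap D^k_\theta (x')$.
\end{enumerate}

We first construct an $N$-system.
Choose $\theta$ so small that $| v_c - u_c (y) | < 1/4$ for all $(y,v) \in D^N_\theta (x)$.
Fix a smooth non-decreasing function $\psi$ that vanishes on $(-\infty,1/3]$ and equals $1$ on $[2/3,\infty)$.
Then $\sum_c \psi (v_c) \ge 1$.
If $\psi (v_c) > 0$, then $u_c (y) > 0$, so $y \in 2 B_{i (c)}$ for a unique point $a_{i (c)}$ of color $c$.
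The index $i (c)$ is the same for all $y \in B (x,\theta \rho (x))$.
Define
	\[ a = \frac{\sum_c \psi (v_c) a_{i (c)}}{\sum_c \psi (v_c)}, \qquad r = \frac{\sum_c \psi (v_c) \rho_{i (c)}}{\sum_c \psi (v_c)}, \qquad g_v = L_a \delta_{1/r} L_a^{-1}, \]
and let $w_x$ be the single letter $g$.
Since balls are convex, $d (a,x) \le 3 \rho (x)$, and moreover $0.97 \le r / \rho (x) \le 1.03$.
Thus $g$ takes values in $B (x,8)$, and
	\[ L_x^{-1} g_v A_x = L_{x^{-1} a} \circ L_{\delta_{1/r} (a^{-1} x)} \circ \delta_{\rho (x) / r}. \]
Translations and dilations are affine, so they commute with the averages that define $a$.
The three parameters in this formula are therefore uniformly bounded together with their derivatives in $v$, which is (b).
Condition (c) holds because $g (y,v)$ is defined without reference to $x$.

\smallskip
\emph{Step 3. Elimination of a parameter.}
We turn a $k$-system with $k \ge 1$ into a $(k-1)$-system.
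Write $v = (v',s)$, $u = u_k$, and $\beta = \theta / 10$.
Choose a uniform $\theta' < \theta / 40$ such that every $u_c$ differs from $u_c (x)$ by less than $\beta / 2$ on $B (x, 4 \theta' \rho (x))$.
Fix a smooth function $\chi \colon \R \to [0,1]$ that vanishes on $(-\infty,-1]$ and equals $1$ on $[1,\infty)$.
For a small $\tau < \beta / 10$ and $j \in \Z$, set
	\[ s_j = j \tau, \qquad \chi_j = \chi \left( (u - s_j) / \beta \right). \]

Let $g$ be a letter of $w_x$, let $| s_j - u (x) | < 4 \beta$, and write $g_j = g_{(v',s_j)}$.
By (b), if $\tau$ is small then the local contact isotopy
	\[ g_j^{-1} \circ g_{(v',s)}, \qquad s_j \le s \le s_{j+1}, \]
maps $B (x, \theta \rho (x) / 4)$ into $B (x, \theta \rho (x) / 2)$.
Multiply its Hamiltonian by $\chi_j$, let $\vartheta_j$ be the resulting flow from time $s_j$ to time $s_{j+1}$, and put $\widehat g_j = g_j \circ \vartheta_j$.
In the chart $A_x$, the vector field of this flow has uniform bounds that are independent of $\tau$.
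We can thus fix a uniform $\tau$ such that the trajectories starting in $B (x, \theta' \rho (x))$ exist and stay in $B (x, 2 \theta' \rho (x))$.
Then $g_j$ and $\widehat g_j$ are letters on $D^{k-1}_{\theta'} (x)$ that satisfy (b).
On this set,
\begin{align} \label{eqn:telescope}
	\widehat g_j = g_{j+1} \ \text{ if } s_j \le u (x) - 2 \beta, \qquad \widehat g_j = g_j \ \text{ if } s_j \ge u (x) + 2 \beta,
\end{align}
because $\chi_j$ equals $1$ or $0$, respectively, near the trajectories.

Let $w_j$ and $\widehat w_j$ be obtained from $w_x$ by replacing each letter $g$ with $g_j$ and $\widehat g_j$, respectively.
Choose integers $p$ and $q$ such that $u (x) - s_p$ and $s_q - u (x)$ lie in $[2 \beta, 4 \beta)$, and define
\begin{align} \label{eqn:word}
	w'_x = w_p \cdot (w_p^{-1} \widehat w_p) \cdot (w_{p+1}^{-1} \widehat w_{p+1}) \cdots (w_{q-1}^{-1} \widehat w_{q-1}).
\end{align}
By (\ref{eqn:telescope}), all choices of $p$ and $q$ give words that agree on $D^{k-1}_{\theta'} (x)$.
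Conditions (a) and (b) are clear.

To verify (c), suppose $D^{k-1}_{\theta'} (x)$ meets $D^{k-1}_{\theta'} (x')$.
Then $d (x,x') < 3 \theta' \rho (x)$, so $| u_c (x) - u_c (x') | < \beta / 2$ for all $c$.
Hence we can use the same $p$ and $q$ at both points, and $w_x$ and $w_{x'}$ agree on $D^k_{\theta / 2} (x)$.
On the intersection of the two small sets, $g_j$ and $\widehat g_j$ depend only on the restriction of $g$ to $D^k_{\theta / 2} (x)$.
The substitutions $g \mapsto g_j$ and $g \mapsto \widehat g_j$ therefore induce homomorphisms of the free groups, and (c) follows.

After $N$ such steps we arrive at a $0$-system, again denoted by $(\theta, w_x)$.
The construction has two further properties.
\begin{enumerate}
	\item[(d)] The word $w_x$ depends only on $\rho$ and the colored points $a_i$ in $B (x, 10 \rho (x))$.
	\item[(e)] If $\rho = 1$ on $B (x,10)$, then $w_x$ reduces to the single letter $\id$.
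\end{enumerate}
Indeed, in case (e) the initial letter is the identity since $r = 1$, and (\ref{eqn:word}) preserves this property.

\smallskip
\emph{Step 4. Substitution.}
Suppose $h$ moves the points of $B (x,10) \subset Z$ by less than $\epsilon$.
For $w_x = g_1^{e_1} \cdots g_l^{e_l}$, set
	\[ w_x (h) = (g_1^{-1} h^{e_1} g_1) \circ \cdots \circ (g_l^{-1} h^{e_l} g_l). \]
The map $L_x^{-1} h L_x$ is $\epsilon$-close to the identity.
By (a) and (b), there is a uniform $\epsilon$ such that $w_x (h)$ is a well-defined topological contact embedding of $B (x, \theta \rho (x) / 2)$, and all partial compositions move points by less than $\theta \rho (x) / 10$.
Cancelling a letter against its inverse does not change the composition.
By (c), the maps $w_x (h)$ therefore agree on overlaps.
They define a map $W$ on $X$ with
\begin{align} \label{eqn:whitney-estimate}
	d (W (x), x) \le \theta \rho (x) / 10.
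\end{align}

If $W (x) = W (x')$, then (\ref{eqn:whitney-estimate}) gives $x' \in B (x, \theta \rho (x) / 2)$, where $W$ is injective.
So $W$ is injective, and $W (X) \subset X$ by (\ref{eqn:whitney-estimate}).
Extend $W$ by the identity outside $X$.
The extension $E (h)$ is continuous, injective, and compactly supported, hence a homeomorphism of $\bH$.
Property (i) follows from (e), and (ii) holds because all letters at $x$ take values in $B (x,8)$.
On a compact subset of $X$, the map $W$ is given by finitely many words.
Together with (\ref{eqn:whitney-estimate}), this proves (iii).

\smallskip
\emph{Step 5. The boundary of $X$.}
It remains to show that $E (h)$ is contact near $\partial X$.
For small $\lambda > 0$, apply the construction to $\rho^\lambda = \max (\rho,\lambda)$.
In Step 1, keep the points $a_i$ with $\rho_i \ge \lambda$ and their colors, extend them to a maximal set for $\rho^\lambda$, and color the new points one at a time.
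No new point lies in $\{ \rho \ge 2 \lambda \}$.

We obtain a topological contact embedding $W^\lambda$ of the $250$-neighborhood of $K$.
By (d), it coincides with $E (h)$ on $\{ \rho \ge 3 \lambda \}$.
Elsewhere both maps move points by less than $\lambda$, by (\ref{eqn:whitney-estimate}).
Thus $W^\lambda \to E (h)$ uniformly on this neighborhood, and Lemma~\ref{lem:closed}(i) completes the proof.
\end{proof}

\section{Isotopy extension and fragmentation} \label{sec:isotopy}

\begin{cor}[Isotopy extension] \label{cor:isotopy-extension}
Let $K \subset V \subset U \subset \bH$ with $K$ compact and $V$, $U$ open, and let $P$ be a compact polyhedron.
Suppose $e_{p,t} \colon V \to U$, $(p,t) \in P \times [0,1]$, is a continuous family of topological contact embeddings, and $e_{p,0}$ is the inclusion.
Then there is a continuous family of contact homeomorphisms $f_{p,t}$, supported in a compact subset of $U$, such that $f_{p,0} = \id$ and $f_{p,t} = e_{p,t}$ on a fixed neighborhood of $K$.
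\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:extension} to $K$ and a relatively compact neighborhood $V' \subset V$.
Subdivide $[0,1]$ so finely that $h = e_{p,t_i}^{-1} \circ e_{p,t}$ is defined on $V'$ and belongs to the domain of $E$ for $t_i \le t \le t_{i+1}$.
For these $t$, set
	\[ f_{p,t} = \left( e_{p,t_i} \circ E (h) \circ e_{p,t_i}^{-1} \right) \circ f_{p,t_i}, \]
where the first factor is extended by the identity.
\end{proof}

\begin{pro}[Fragmentation] \label{pro:fragmentation}
On a closed contact manifold, every contact homeomorphism close to the identity is a product of contact homeomorphisms compactly supported in Darboux balls.
A contact homeomorphism between closed contact manifolds is a uniform limit of contact diffeomorphisms if and only if it is joined to one by a path of contact homeomorphisms.
\end{pro}

\begin{proof}
Fix a Riemannian metric.
Choose compact sets $K_1, \ldots, K_r$ covering $M$ and $\eta > 0$, such that the closed $r \eta$-neighborhood $K_j^+$ of $K_j$ lies in a ball $U_j$ that is relatively compact in a Darboux chart.
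Let $E_j$ be the operator of Theorem~\ref{thm:extension} for $K_j^+ \subset U_j$, with (ii) valid for Riemannian balls of radius $\eta$.
For $h_0$ close to the identity, define $h_j = E_j (h_{j-1})^{-1} \circ h_{j-1}$.
By (i), (ii), and induction, $h_j$ is the identity on the closed $(r-j) \eta$-neighborhood of $K_1 \cup \dots \cup K_j$.
Thus $h_r = \id$, which proves the first statement.

By Lemma~\ref{lem:closed}(ii), the identity path component of $\TCont (M)$ is consequently open, and consists of uniform limits of elements of $\Diff_0 (M,\xi)$.
The second statement follows.
\end{proof}

\section{Families of smoothings} \label{sec:families}
Let $M$ be a topological contact manifold, $Q$ a parameter space, and $O \subset Q \times M$ open.

\begin{dfn}[Family of smoothings]
A \emph{family of smoothings} $\sigma = \{ \sigma_q \}$ on $O$ is a maximal atlas of charts $(q,y) \mapsto (q, c_q (y))$ with the following properties.
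Each $c_q$ is a continuous family of topological contact embeddings of an open subset of $\bH$.
The coordinate changes are contact embeddings whose derivatives of all orders are continuous in $(q,y)$.
\end{dfn}

A family of embeddings is called \emph{smooth} from $\sigma_q$ to $\sigma'_q$ if it has this last property in charts.
Families of smoothings can be pulled back by continuous maps of the parameter space, and by continuous families of topological contact embeddings.

Families over subpolyhedra $Q_1$ and $Q_2$ that agree over $Q_1 \cap Q_2$ glue uniquely to a family over $Q_1 \cup Q_2$.
Indeed, local charts $c^1_q$ and $c^2_q$ differ over the intersection by a smooth family $\vartheta_q$.
If $\pi \colon Q_2 \to Q_1 \cap Q_2$ is a local retraction, then $c^1_q$ and $c^2_q \circ \vartheta_{\pi (q)}$ fit together to a chart.
The same argument applies after multiplying the parameter spaces by a fixed space.

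Let $\Sm (M)$ be the simplicial set whose $k$-simplices are the families on $\Delta^k \times M$.
For compact $K \subset M$, define $\Sm (K)$ by germs of families along $\Delta^k \times K$.
By gluing, a map from a finite complex $P$ to one of these simplicial sets is the same as a family, or a germ of a family, parametrized by $P$.
They are Kan complexes, because a simplex retracts onto its horns.

\begin{lem}[Gray stability] \label{lem:gray}
Let $Q$ be a compact polyhedron, $\sigma$ a family on $Q \times U$, and $C \subset U$ compact.
For $(q,q')$ near the diagonal of $Q \times Q$, there is a family of embeddings $T_{q,q'}$ of a fixed neighborhood of $C$ into $U$, smooth from $\sigma_q$ to $\sigma_{q'}$, such that $T_{q,q}$ is the inclusion.
If $\sigma$ is a constant family outside a compact subset of $U$, then the $T_{q,q'}$ can be chosen to be homeomorphisms of $U$ supported in a fixed compact set.
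\end{lem}

\begin{proof}
Near each point of $Q \times U$, a chart gives the solution $c_{q'} \circ c_q^{-1}$.
Let $T$ and $T'$ be two local solutions.
In a chart for $\sigma_q$, the contact embedding $T_{q,q'}^{-1} \circ T'_{q,q'}$ tends to the inclusion with all derivatives as $q' \to q$.
It thus corresponds to a small function in Lychagin's chart.
Multiply this function by a cut-off function of $(q,y)$ that is smooth in $y$, and compose the resulting embedding with $T$.
For $q'$ near $q$, this is a solution that equals $T$ in the interior of the set where the cut-off function vanishes, and $T'$ in the interior of the set where it equals $1$.
Finitely many such interpolations patch the local solutions along $Q \times C$.
For the last statement, begin with the solution $T = \id$ outside a compact set.
\end{proof}

Composing finitely many of these maps gives the following.

\begin{cor} \label{cor:gray}
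Let $P$ be a compact polyhedron, and $\sigma$ a family on $P \times [0,1] \times M$ that is constant outside a compact subset of $M$.
Then $\sigma_{p,t} = f_{p,t}^* \sigma_{p,0}$ for a continuous family of contact homeomorphisms with $f_{p,0} = \id$, supported in a compact set.
\end{cor}

For a family that is only given near a compact set, such a composition may leave the domain.
The proof of the next theorem pushes it back after each step.

\begin{thm}[Flexibility] \label{thm:flexibility}
For compact sets $K \subset L \subset M$, the restriction $\Sm (L) \to \Sm (K)$ is a Kan fibration.
\end{thm}

\begin{proof}
For compact sets $K$ and $C$ we have
\begin{align} \label{eqn:pullback}
	\Sm (K \cup C) = \Sm (K) \times_{\Sm (K \cap C)} \Sm (C).
\end{align}
Since $L$ is a finite union of compact subsets of charts, we may therefore assume $M \subset \bH$.
Let $P$ be a simplex, $Q = P \times [0,1]$, and $m = \dim Q$.
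We are given open sets $U \subset V$ containing $K$ and $L$, respectively, a family $\sigma_{p,t}$ on $Q \times U$, and an extension $\widetilde \sigma_p$ of $\sigma_{p,0}$ to $P \times V$.
We must extend $\widetilde \sigma$ over $Q$, so that it agrees with $\sigma$ near $K$.

By Theorem~\ref{thm:convex}, there is a compact domain $N_0 \subset U$ with $K \subset \Int N_0$, whose boundary is convex for $\xi_0$.
An outward contact vector field defines an exterior collar of $\partial N_0$ in $U$.
We scale its coordinate $s$ so that $0 \le s \le 2m+4$.
Let $N_a$ be the union of $N_0$ and $\{ s \le a \}$.
Take $T_{q,q'}$ from Lemma~\ref{lem:gray} with $C = N_{2m+4}$.

\smallskip
\emph{Step 1.}
We construct a family $G_q$ of homeomorphisms of $U$, smooth from $\sigma_q$ to $\sigma_q$, such that
\begin{align} \label{eqn:compression}
	G_q = \id \ \text{ on } N_0, \qquad G_q (N_{m+2}) \subset N_{m+1}.
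\end{align}
For $1 \le j \le m+1$, let $\Sigma_j = \{ j - 1 < s < m + 2 + j \}$.
Cutting off the contact vector field $- \partial / \partial s$ gives an element of $\Diff_0 (\Sigma_j,\xi_0)$ that maps $N_{m+1+j}$ into $\Int N_j$.
This is an open condition in the $C^0$-topology.
The identity is a contact homeomorphism from $\xi_0$ to $\sigma_q$.
Hence by Lemma~\ref{lem:conjugation}, for each $q$ there is a $\sigma_q$-smooth contact isotopy $g_{j,q}^t$, compactly supported in $\Sigma_j$, with
	\[ g_{j,q}^1 (N_{m+1+j}) \subset \Int N_j. \]
Conjugation by $T_{q,q'}$ shows that these isotopies can be chosen as smooth families over a neighborhood of any given point of $Q$, for all $j$ at once.

Since $\dim Q = m$, these neighborhoods have a finite open refinement consisting of $m+1$ collections of pairwise disjoint sets.
Over the union $O_j$ of the $j$-th collection, we then have a family $g_{j,q}^t$.
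Choose continuous functions $\mu_j \colon Q \to [0,1]$ supported in $O_j$ with $\max_j \mu_j = 1$, and put
	\[ G_q = g_{m+1,q}^{\mu_{m+1} (q)} \circ \cdots \circ g_{1,q}^{\mu_1 (q)}, \]
where the $j$-th factor is the identity for $q \notin O_j$.
All factors fix $N_0$ pointwise.
Given $q$, choose $j$ with $\mu_j (q) = 1$.
The factors of index less than $j$ are supported in $N_{m+1+j}$, and so they preserve this set, which contains $N_{m+2}$.
The $j$-th factor maps it into $N_j$, and the remaining factors fix $N_j$ pointwise.
This proves (\ref{eqn:compression}).

\smallskip
\emph{Step 2.}
Subdivide $[0,1]$ so finely that $T_{(p,t),(p,t_i)}$ maps $N_{m+1}$ into $\Int N_{m+2}$ for $t_i \le t \le t_{i+1}$.
Define embeddings $J_{p,i} \colon \Int N_{m+2} \to U$ by letting $J_{p,0}$ be the inclusion, and
	\[ J_{p,i+1} = J_{p,i} \circ T_{(p,t_{i+1}),(p,t_i)} \circ G_{(p,t_{i+1})}. \]
They are well-defined by (\ref{eqn:compression}), and $J_{p,i}$ is smooth from $\sigma_{p,t_i}$ to $\sigma_{p,0}$.
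On $\Int N_0$, set
	\[ e_{p,t} = J_{p,i} \circ T_{(p,t),(p,t_i)}, \qquad t_i \le t \le t_{i+1}. \]
These formulas match at the division points, because $G_q = \id$ on $N_0$.
Thus $e_{p,t} \colon \Int N_0 \to U$ is smooth from $\sigma_{p,t}$ to $\sigma_{p,0}$, and $e_{p,0}$ is the inclusion.

Corollary~\ref{cor:isotopy-extension} gives contact homeomorphisms $f_{p,t}$, compactly supported in $U$, that agree with $e_{p,t}$ near $K$.
The family $f_{p,t}^* \widetilde \sigma_p$ on $Q \times V$ is the required extension.
\end{proof}

\section{The classification theorem} \label{sec:classification}
A \emph{formal smoothing} of $M$ is a germ along the diagonal of $M \times M$ of a family of smoothings parametrized by the first factor.
In other words, it is a smooth contact structure on the fibers of the tangent microbundle.
Adding a parameter in $\Delta^k$ defines a Kan complex $\Sf (M)$, and germs along the diagonal of a compact set $K$ define $\Sf (K)$.
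Regarding a smoothing as a constant family gives natural maps $D \colon \Sm \to \Sf$.

The complexes $\Sf (K)$ satisfy (\ref{eqn:pullback}), and their restriction maps are Kan fibrations too.
To extend a homotopy $\sigma_{t,x}$ given for $x$ near $K$, replace it by $\sigma_{\chi (x) t, x}$, where $\chi$ is a cut-off function equal to $1$ near $K$.
The next proposition is thus an instance of Gromov's $h$-principle for flexible sheaves \cite[Section~2.2.1]{Gro}.
We include the argument, since $M$ need not be a polyhedron.

\begin{pro} \label{pro:h-principle}
The map $D$ is a weak equivalence over every compact subset of $M$, and over $M$ itself.
\end{pro}

\begin{proof}
Call a compact set \emph{good} if $D$ is a weak equivalence over it.
If $K$, $L$, and $K \cap L$ are good, then so is $K \cup L$, by (\ref{eqn:pullback}) and flexibility.
A decreasing intersection of good sets is good, because both complexes turn it into a filtered colimit.
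A point $x$ is good: restricting the parameter to $x$ is a left inverse of $D$, and contracting the parameter to $x$ in a chart shows it is a homotopy inverse.

We show by induction on the dimension that each coordinate box $K = K' \times [0,1]$ in a chart is good.
Suppose $\phi \colon \partial \Delta^k \to \Sm (K)$ is given, together with an extension $\psi \colon \Delta^k \to \Sf (K)$ of $D \phi$.
A \emph{solution} over a compact subset of $K$ is an extension $\overline \phi$ of $\phi$ to $\Delta^k$ over that subset, together with a homotopy from $D \overline \phi$ to $\psi$ relative to $\partial \Delta^k$.
We need a solution over $K$.

Each slice $K' \times \{ t \}$ is good, so it carries a solution that is unique up to homotopy.
Being a germ, this solution extends over a neighborhood of the slice.
Hence $[0,1]$ can be subdivided so that there is a solution over each $K' \times [t_i,t_{i+1}]$.
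The two solutions over the slice at $t_i$ are homotopic.
By flexibility of $\Sm$ and $\Sf$, the homotopy extends over $K' \times [t_i,t_{i+1}]$.
Proceeding from left to right, we make the solutions agree, and glue them.

It follows that finite unions of boxes in a chart are good, then all compact subsets of a chart, and then all compact sets.
Finally, $\Sm (M)$ and $\Sf (M)$ are the limits of the towers of fibrations defined by a compact exhaustion of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
It remains to identify $\Sf (M)$ with the space of lifts.
This is the standard microbundle argument \cite[Essays IV and V]{KS}, which we recall.

Over a singular simplex $f \colon \Delta^k \to M$, consider the germs of continuous families of charts $c_q$ with $c_q (0) = f (q)$.
They form the principal $\TCont_n$-bundle classified by $\tau_M$.
Every germ of a family of smoothings along the graph of $f$ has a chart of this kind.
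Indeed, such charts exist locally in $\Delta^k$, and they can be patched over the cubes of a fine subdivision by the gluing argument in Section~\ref{sec:families}.
The simplices of the associated $F_n$-bundle are therefore precisely these germs of families.
The sections of this bundle are the lifts of $\tau_M$.

For a map $f \colon P \to M$, let $\Sf (f)$ be the complex of germs of families along the graph of $f$.
If $P$ is a locally finite polyhedron, then by gluing, $\Sf (f)$ is the space of sections of the $F_n$-bundle over $P$.
Milnor's homotopy theorem for microbundles \cite{Mil}, whose proof preserves the structure group, shows that $\Sf (f)$ is invariant under homotopies of $f$, and hence under homotopy equivalences of $P$.
Taking for $f$ a homotopy equivalence from a locally finite polyhedron identifies $\Sf (M) = \Sf (\id)$ with the space of lifts.

For closed $M$, the components of $\Sm (M)$ are the isotopy classes by Corollary~\ref{cor:gray}.
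\end{proof}

For a smooth contact manifold $(N,\xi)$, let $\Sm_c (N)$ be the complex of families that equal $\xi$ outside a compact set.
It is the colimit, over compact smooth domains $L \subset N$, of the fibers of $\Sm (L) \to \Sm (\partial L)$ over $\xi$.
By flexibility and Proposition~\ref{pro:h-principle}, each fiber is equivalent to its formal counterpart, which is the space of sections over $L$ relative to $\partial L$.
If $N$ is a quotient of $\bH$ by a discrete group of left translations, then the left invariant charts trivialize the bundle.
We obtain a relative version of the theorem.

\begin{cor} \label{cor:relative}
For such a quotient $N$, the natural map from $\Sm_c (N)$ to the space $\Map_c (N,F_n)$ of compactly supported maps is a weak equivalence.
\end{cor}

\begin{lem} \label{lem:connected}
The space $F_n$ is connected.
\end{lem}

\begin{proof}
Let $f$ be a germ in $\TCont_n$, and choose a contact embedding $g$ so close to $f$ that Theorem~\ref{thm:extension} applies to $h = g^{-1} f$ and $K = \{ 0 \}$.
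The germs at $0$ of $g \circ \delta_t E (h) \delta_t^{-1}$ join $g$ to $f$.
Composing them with left translations makes them fix $0$.
\end{proof}

\section{Groups of contact diffeomorphisms and contact homeomorphisms} \label{sec:groups}
We identify a group of maps with its singular complex.
Diffeomorphism groups carry the $C^\infty$-topology, and homeomorphism groups the $C^0$-topology.
In the compactly supported case, each simplex is required to have compact support.

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
By Corollary~\ref{cor:gray}, the map $\TCont (M) \to \Sm (M)$, $f \mapsto f^* \xi$, is a Kan fibration.
Its fiber over $\xi$ is $\Diff (M,\xi)$.
The smoothing $\xi$ reduces the structure group of the tangent microbundle to $U (n)$, and the reduction is the unitary frame bundle of $\xi$.
Thus $\Sm (M) \simeq \Gamma (\xi)$ by Theorem~\ref{thm:classification}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:morlet}]
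In the same way, $\TCont_c (\bH) \to \Sm_c (\bH)$ is a Kan fibration, and it is a principal $\Diff_c (\bH,\xi_0)$-bundle over its image.
The homotopy $h \mapsto \delta_t h \delta_t^{-1}$ contracts the total space.
The image is therefore the component of $\xi_0$, and it is a classifying space for $\Diff_c (\bH,\xi_0)$.
By Corollary~\ref{cor:relative}, $\Sm_c (\bH) \simeq \Omega^{2n+1} F_n$.
\end{proof}

Proposition~\ref{pro:fragmentation} translates Theorem~\ref{thm:groups} into statements about uniform limits.
An element of $\TCont (M)$ is a uniform limit of contact diffeomorphisms if and only if its image in $\pi_0 \Gamma (\xi)$ is the base point.
Moreover, the $C^0$-closure of $\Diff_0 (M,\xi)$ in $\Diff (M,\xi)$, divided by $\Diff_0 (M,\xi)$, is the cokernel of $\pi_1 \TCont (M) \to \pi_1 \Gamma (\xi)$.

\section{Dimension three} \label{sec:three}
We use the following results.
In (2)--(4), the boundary is fixed and isotopies are relative to it.
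\begin{enumerate}
	\item The group $\Diff_c (\R^3,\xi_0)$ is contractible \cite{EM}.
	\item A tight contact structure on the ball that is standard near the boundary is isotopic to the standard one \cite{Eli}.
	\item A solid torus whose convex boundary has two longitudinal dividing curves carries a unique tight contact structure up to isotopy \cite[Section~4]{Hon}.
	\item Suppose both boundary components of $T^2 \times [0,1]$ are convex with two dividing curves, of slopes $0$ and $-1$. Then there are exactly two minimally twisting tight contact structures up to isotopy, and they are distinguished by their relative Euler classes \cite[Section~4]{Hon}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By (1) and Theorem~\ref{thm:morlet}, $\pi_k F_1 = 0$ for $k \ge 4$.
By Lemma~\ref{lem:connected}, only $k = 1, 2, 3$ remain.

In the coordinates $(x,y,\zeta)$ with $\zeta = z - x y / 2$, we have $\xi_0 = \ker (d\zeta + y \, dx)$.
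The shifts in $x$ and in $\zeta$ are left translations.
Define
	\[ N_3 = \bH, \qquad N_2 = \bH / (x \sim x + 1), \qquad N_1 = N_2 / (\zeta \sim \zeta + 1). \]
Then $N_k = T^{3-k} \times \R^k$, and the dilations of $\bH$ cover linear contractions of $\R^k$.
Let $p$ denote the projection from $N_k$ or $\bH$ to $\R^k$.

Let $P_3$ be a round ball, and $P_2 = \{ y^2 + \zeta^2 \le 1 \}$.
The boundary of $P_2$ is transverse to the contact vector field $y \partial_y + \zeta \partial_\zeta$, and has two longitudinal dividing curves.
Let $P_1$ be $\{ 0 \le y \le 1 \}$, with its boundary perturbed as in (4).

Represent a class $c \in \pi_k F_1$ by a map $\R^k \to F_1$ supported in a small ball.
By Corollary~\ref{cor:relative} and its proof, $c \circ p$ is realized by a smoothing $\sigma_c$ of $N_k$ that equals $\xi_0$ outside a compact subset of $\Int P_k$.
By Moise's theorem \cite{Moi, Mun}, a compactly supported topological isotopy turns $\sigma_c$ into a contact structure on the smooth manifold $P_k$.
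We claim this structure is isotopic to $\xi_0$.

Realize $c^{-1}$ by a smoothing that is standard outside a compact set disjoint from $P_k$.
The two modifications together define a smoothing in the component of $\xi_0$ in $\Sm_c (N_k)$.
By Corollary~\ref{cor:gray}, $(P_k,\sigma_c)$ thus embeds in $(N_k,\xi_0)$, by an embedding that is topologically isotopic to the inclusion.
In particular it is tight, and (2) and (3) prove the claim for $k = 3$ and $k = 2$.

Let $k = 1$.
Each slab $\{ a \le y \le b \}$ of $(N_1,\xi_0)$ is minimally twisting \cite[Section~4]{Hon}, and hence so is $(P_1,\sigma_c)$.
The difference of the Euler classes of $\sigma_c$ and $\xi_0$ is an element $e (c) \in H^2_c (N_1;\Z) \cong \Z^2$.
It depends only on $c$ by Corollary~\ref{cor:gray}, and it is additive for modifications with disjoint supports.
So $e$ is a homomorphism, which by (4) takes at most two values.
Hence $e = 0$, and (4) proves the claim.

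Therefore $\sigma_c = f^* \xi_0$ for a contact homeomorphism $f$ of $N_k$ that is isotopic to the identity through compactly supported homeomorphisms.
Lifting the isotopy gives a contact homeomorphism $\widetilde f$ of $\bH$ that commutes with the deck transformations, and is supported in $p^{-1} (B)$ for a Euclidean ball $B$ centered at $0$.
The deck transformations are isometries and act cocompactly on $p^{-1} (\overline B)$, so $\widetilde f$ moves points by a bounded distance.
Hence $\delta_t \widetilde f \delta_t^{-1} \to \id$ uniformly as $t \to 0$.

Pulling back $\xi_0$ by this path joins the lift of $\sigma_c$ to $\xi_0$, through smoothings that are standard outside $p^{-1} (B)$.
The associated maps to $F_1$ form a null-homotopy of $c \circ p$ relative to the complement of this set.
Restricting it to a section of $p$ shows that $c$ is trivial.

Thus $F_1$ is weakly contractible, and the remaining statements follow from Theorems~\ref{thm:classification} and \ref{thm:groups}.
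\end{proof}

\section{Existence of topological contact structures} \label{sec:existence}
We need two relative existence theorems.
Let $V$ be a manifold of dimension $m = 2n+1 \ge 5$, and $A \subset V$ a closed set.
\begin{enumerate}
	\item[(KS)] Suppose $V$ is a topological manifold with a smooth structure near $A$. Every lift of its tangent microbundle to $BO (m)$ that extends the given one near $A$ is homotopic, relative to a neighborhood of $A$, to the lift of a smooth structure extending the given one \cite[Essay~V, Section~2]{KS}.
	\item[(BEM)] Suppose $V$ is smooth. An almost contact structure that is a contact structure near $A$ is homotopic, relative to a neighborhood of $A$, to a contact structure \cite[Theorem~1.1]{BEM}.
\end{enumerate}
The inclusions of groups of germs give a commutative square
	\[ \begin{array}{ccc} BU (n) & \longrightarrow & BO (m) \\ \downarrow & & \downarrow \\ B\TCont_n & \longrightarrow & B\Top (m), \end{array} \]
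in which we take all maps to be fibrations.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $\lambda \colon M \to B\TCont_n$ be the given lift.
Cover $M$ by finitely many compact sets, each contained in an open set homeomorphic to $\R^m$, and add them one at a time.
So suppose that near a compact set $A$ there is a topological contact structure whose lift equals $\lambda$.
Let $C \subset V \cong \R^m$ be the next compact set.
Choose a compact neighborhood $C^+ \subset V$ of $C$, and put $A' = A \cap C^+$.

Since $V$ is contractible and $F_n$ is non-empty, $\lambda |_V$ lifts to a map $\mu \colon V \to BU (n)$.
By Theorem~\ref{thm:classification}, a neighborhood of $A'$ has a smoothing whose lift is homotopic to $\mu$ over $\lambda$.
After changing $\mu$ by a homotopy over $\lambda$, we may assume that it equals this lift near $A'$.

Apply (KS) to the composition of $\mu$ with $BU (n) \to BO (m)$, and lift the resulting homotopy to $BU (n)$.
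Then $V$ has a smooth structure extending that of the smoothing near $A'$, and $\mu$ becomes an almost contact structure on $V$ that is a contact structure near $A'$.
By (BEM), a further homotopy turns $\mu$ into the lift of a contact structure on $V$.
Both homotopies lie over the tangent microbundle and are constant near $A'$.

This contact structure induces the given topological contact structure near $A \cap C$, so the two glue to a topological contact structure near $A \cup C$.
Project the homotopy of $\mu$ to $B\TCont_n$, and cut it off by a function that is supported in $\Int C^+$ and equals $1$ near $C$.
We obtain a vertical homotopy of $\lambda$ that is constant near $A$, and ends at a lift equal to that of the new structure near $A \cup C$.
This completes the induction.
\end{proof}

Finally, existence and uniqueness of smoothings in a given dimension can be tested on a single manifold.
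By \cite{BEM}, the torus $T^{2n+1}$ carries a contact structure $\xi$ that is trivial as a complex vector bundle.

\begin{cor} \label{cor:torus}
The following statements are equivalent.
\begin{enumerate}
	\item[(i)] The space $F_n$ is $(2n+1)$-connected.
	\item[(ii)] Every closed topological contact manifold of dimension $2n+1$ has a smoothing, unique up to isotopy.
	\item[(iii)] Every contact homeomorphism from $(T^{2n+1},\xi)$ to a smooth contact manifold is a uniform limit of contact diffeomorphisms.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:classification} and obstruction theory, (i) implies (ii).
By Proposition~\ref{pro:fragmentation}, (ii) implies (iii), and (iii) implies that all smoothings of the torus are isotopic.
In that case every map $T^{2n+1} \to F_n$ is null-homotopic.
Suppose $\pi_k F_n$ is the first non-zero homotopy group, and $k \le 2n+1$.
Then $k \ge 1$ by Lemma~\ref{lem:connected}.
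Compose the projection $T^{2n+1} \to T^k$, a map $T^k \to S^k$ of degree one, and an essential map $S^k \to F_n$.
The result is non-trivial on $\pi_1$ if $k = 1$, and on $H_k$ otherwise, a contradiction.
\end{proof}

\begin{que}[Homotopy groups of $F_n$]
For $n \ge 2$, what is the connectivity of $F_n$, and what is the image of $\pi_k F_n$ in $\pi_k (\Top / O)$?
\end{que}

\begin{thebibliography}{BEM}

\bibitem[Ban]{Ban} A.~Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, Dordrecht, 1997.

\bibitem[BEM]{BEM} M.~S. Borman, Y.~Eliashberg, and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. \textbf{215} (2015), 281--361.

\bibitem[BL]{BL} D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of diffeomorphisms. I}, Trans. Amer. Math. Soc. \textbf{196} (1974), 1--36.

\bibitem[\v Cer]{Cer} A.~V. \v Cernavski\u\i, \emph{Local contractibility of the group of homeomorphisms of a manifold}, Mat. Sb. \textbf{79} (1969), 307--356.

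\bibitem[CGZ]{CGZ} D.~Cristofaro-Gardiner and B.~Zhang, \emph{Topological symplectic manifolds and bi-Lipschitz structures}, preprint, 2026.

\bibitem[DRS]{DRS} G.~Dimitroglou Rizell and M.~G. Sullivan, \emph{$C^0$-limits of Legendrian submanifolds}, preprint, 2022.

\bibitem[EK]{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971), 63--88.

\bibitem[Eli]{Eli} Y.~Eliashberg, \emph{Contact $3$-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992), 165--192.

\bibitem[EM]{EM} Y.~Eliashberg and N.~Mishachev, \emph{The space of tight contact structures on $\R^3$ is contractible}, arXiv:2108.09452.

\bibitem[EP]{EP} Y.~Eliashberg and D.~Pancholi, \emph{Honda--Huang's work on contact convexity revisited}, arXiv:2207.07185.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Partial differential relations}, Springer, Berlin, 1986.

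\bibitem[Hon]{Hon} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000), 309--368.

\bibitem[HH]{HH} K.~Honda and Y.~Huang, \emph{Convex hypersurface theory in contact topology}, arXiv:1907.06025.

\bibitem[Jok]{Jok} D.~Joksimovi\'c, \emph{No symplectic-Lipschitz structures on $S^{2n \ge 4}$}, arXiv:2106.04290.

\bibitem[KS]{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem[Mil]{Mil} J.~Milnor, \emph{Microbundles. I}, Topology \textbf{3} (1964), suppl.~1, 53--80.

\bibitem[Moi]{Moi} E.~E. Moise, \emph{Geometric topology in dimensions $2$ and $3$}, Springer, New York, 1977.

\bibitem[MS1]{MS1} S.~M\"uller and P.~Spaeth, \emph{Topological contact dynamics I: symplectization and applications of the energy-capacity inequality}, arXiv:1110.6705.

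\bibitem[MS2]{MS2} S.~M\"uller and P.~Spaeth, \emph{Gromov's alternative, contact shape, and $C^0$-rigidity of contact diffeomorphisms}, arXiv:1310.0527.

\bibitem[Mun]{Mun} J.~Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960), 521--554.

\bibitem[SS]{SS} B.~Serraille and V.~Stojisavljevi\'c, \emph{On certain $C^0$-aspects of contactomorphism groups}, preprint, 2024.

\bibitem[Sie]{Sie} L.~C. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. \textbf{47} (1972), 123--163.

\bibitem[Sto]{Sto} M.~Stoki\'c, \emph{New steps in $C^0$ symplectic and contact geometry of smooth submanifolds}, arXiv:2202.07996.

\bibitem[Sul]{Sul} D.~Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in: Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

\bibitem[Ush]{Ush} M.~Usher, \emph{Local rigidity, contact homeomorphisms, and conformal factors}, arXiv:2001.08729.

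\end{thebibliography}

\end{document}
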